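\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fy}{\mathfrak y}
\newcommand{\FS}{\mathfrak S}
\newcommand{\bt}{\mathbf t}
\newcommand{\Ber}{\operatorname{Ber}}
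\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tab}{\operatorname{Tab}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title{Multiple Bernoulli series, Kac polynomials, and character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the space spanned by the polynomial pieces of Witten's volume function for flat $\mathrm{SU}(n)$-connections on a surface with boundary. Its Hilbert series is a Kac polynomial, and its differential equations are the relations in the pure cohomology ring of the complex character variety. The moduli spaces of unitary connections span the middle homology of this variety. Affine multiple Bernoulli series give in the same way the Kac polynomials of all quivers, and an elementary proof of their positivity.
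\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\Lambda$ be a lattice in a real vector space $V$, with dual lattice $\Gamma$, and let $\Phi$ be a list of nonzero vectors of $\Lambda$ spanning $V$. The \emph{multiple Bernoulli series} is
\[
\CB(\Phi,\Lambda)(v)=\sum_{\gamma}\frac{e^{2i\pi\langle\gamma,v\rangle}}{\prod_{\phi\in\Phi}2i\pi\langle\phi,\gamma\rangle},
\]
the sum being over the $\gamma\in\Gamma$ for which the denominator is not zero. A \emph{tope} is a connected component of the complement of the $\Lambda$-translates of the hyperplanes spanned by elements of $\Phi$. On each tope $\tau$ the series is a polynomial $\Ber(\Phi,\Lambda,\tau)$ (\cite{sze}, \cite[\S5]{bv}). This paper is about the vector space $\CD(\Phi)$ spanned by these polynomials. In dimension one they are the translates of a Bernoulli polynomial, and $\CD(\Phi)$ consists of all polynomials of degree at most $|\Phi|$.

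The analogous space for a multispline is the Dahmen--Micchelli space, whose dimension is the number of bases in $\Phi$ (\cite{dm}, \cite{dp}). By Hausel--Sturmfels \cite{hs}, its differential equations are the relations in the cohomology ring of a toric hyperk\"ahler variety. Boysal and Vergne \cite{bv} showed that multiple Bernoulli series cross walls much as multisplines do. We prove that the theorems of Dahmen--Micchelli and Hausel--Sturmfels also have counterparts for the series that compute volumes of moduli spaces of flat unitary bundles.

\medskip

Fix $g\geq0$ and $k\geq1$ with $2g-2+k>0$. Let $\ft=\{v\in\R^n:\sum v_a=0\}$ and $\Lambda=\ft\cap\Z^n$. Let $\Phi$ consist of the coroots $e_a-e_b$, $a<b$, each repeated $2g-2+k$ times. For $v=(v^1,\dots,v^k)\in\ft^k$ put
\begin{equation}\label{eq:W}
\CW(v)=\sum_{w_2,\dots,w_k\in\FS_n}\sgn(w_2\cdots w_k)\,\CB(\Phi,\Lambda)(v^1+w_2v^2+\cdots+w_kv^k).
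\end{equation}
By Witten's formula \cite{wi}, $\CW(v)$ is, up to sign and normalization, the symplectic volume of the moduli space of flat $\mathrm{SU}(n)$-connections on a surface of genus $g$ with $k$ boundary holonomies $\exp(2i\pi v^i)$. Let $\CD_n$ be the complex span of the polynomial pieces of $\CW$. Let $J_n\subset S(\ft^k)$ be the ideal of constant coefficient differential operators annihilating $\CD_n$.

Let $\mu=(\mu^1,\dots,\mu^k)$ be a $k$-tuple of partitions of $n$. We denote by $\CD_n^\mu$ the space of polynomials of $\CD_n$ that are alternating under the Young subgroup $\FS_\mu\subset\FS_n^k$. The \emph{comet-shaped quiver} has a central vertex with $g$ loops, and $k$ legs. We put the dimension $n$ at the center, and $n-\mu^i_1$, $n-\mu^i_1-\mu^i_2,\dots$ along the $i$-th leg. The \emph{Kac polynomial} $A_\mu(q)$ counts the absolutely indecomposable representations over $\mathbb F_q$ with these dimensions.

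\begin{theorem}\label{T:main}
The space $\CD_n$ is graded by the degree. With $d=(g-1)n^2+k\binom n2+1$, we have for every $\mu$
\[
\sum_j\dim(\CD_n^\mu)_j\,q^j=q^{d}A_\mu(q^{-1}).
\]
\end{theorem}

For $\mu^i=(1^n)$ this is the Hilbert series of $\CD_n$. For $k=1$ and $\mu=(n)$ we obtain the Kac polynomial of the quiver with one vertex and $g$ loops. For example, take $\mathrm{SU}(3)$, $g=2$ and $k=1$. The volume polynomials have degree $9$ and span a space of dimension $36$. Its alternating part has Hilbert series $q^3+q^5+q^6+q^7+q^8+q^9$, in agreement with the Kac polynomial $q^{10}+q^8+q^7+q^6+q^5+q^4$ for pairs of $3\times3$ matrices.

\medskip

We then pass to the complex group. For generic $v\in\ft_\C^k$, let $X(v)$ be the variety of $\mathrm{GL}_n(\C)$-local systems on the surface with boundary monodromies conjugate to $\exp(2i\pi v^i)$. It is a smooth affine variety of dimension $2d$, with a holomorphic symplectic form $\omega$. For real $v$ it contains the moduli space $N(v)$ of $\mathrm U(n)$-local systems, a compact manifold of real dimension $2d$. The eigenlines $L^i_a$ of the monodromies define a ring homomorphism
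\[
\kappa:S(\ft^k)\longrightarrow H^*(X(v),\C),\qquad e^i_a-e^i_b\mapsto c_1\bigl(L^i_a\otimes(L^i_b)^{-1}\bigr).
\]
Its image lies in the \emph{pure part} $PH=\bigoplus_jW_jH^j$, where $W$ is the weight filtration.

\begin{theorem}\label{T:char}
Let the eigenvalues $e^{2i\pi v^i_a}$ lie in a suitable dense Zariski open set.

(a) The map $\kappa$ induces an isomorphism of rings $S(\ft^k)/J_n\simeq PH(X(v))$. The ideal $J_n$ is also the ideal of relations between the classes $\kappa(e^i_a-e^i_b)$ that hold in all the compact spaces $N(v')$.

(b) The homology $H_{2d}(X(v),\mathbb Q)$ is spanned by the parallel transports of the cycles $N(v')$. Taking the period of $\omega^d$, as a function of $v$, is an isomorphism $H_{2d}(X(v),\C)\simeq\CD_n$.
\end{theorem}

Thus Witten's formula for the compact group gives a presentation of the pure cohomology ring of the complex character variety. Particular relations on the spaces $N(v)$ were known from vanishing theorems such as those of Earl--Kirwan \cite{ek}. Tautological generation of the pure part is due to McGerty--Nevins \cite{mn}. Its Betti numbers were predicted in \cite{hlrv1}, and were computed for the twisted character variety of a closed surface by Schiffmann--Vasserot \cite{sv}. What Theorem \ref{T:char} adds is the ring structure and the description of the cycles. Its proof combines Theorem \ref{T:main} with theorems of Mellit.

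In Section \ref{S:affine} we treat affine multiple Bernoulli series. For \emph{every} quiver and dimension vector, we obtain a series whose polynomial pieces give the Kac polynomial (Theorem \ref{T:quiver}). In particular the coefficients of this polynomial are nonnegative. This was conjectured by Kac \cite{kac}. It was proved for indivisible dimension vectors in \cite{cbvdb}, for quivers with a loop at each vertex in \cite{moz}, and in general in \cite{hlrv3} and \cite{dav}. The general proofs rest on purity theorems in algebraic geometry, while the one given here uses Fourier series and symmetric functions.

\medskip

The method is to filter one graded module $\CM$ in two ways. This module is generated by the Fourier coefficients of the series and of the series of smaller rank. In Section \ref{S:support} we filter it by the supports of the corresponding distributions. The graded pieces are built from the spaces $\CD$. This step applies to any list $\Phi$ and gives the differential equations of $\CD(\Phi)$, in particular for every compact simple group. In Sections \ref{S:specht} and \ref{S:witten} we filter $\CM$ by the coincidences between the coordinates of $\gamma$, and Hall--Littlewood functions appear. This step is special to type $A$, and we do not obtain the Hilbert series for the other groups.

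The first filtration is a periodic version of the filtration by poles of \cite{brv} and \cite{dp}. The resulting freeness resembles Efimov's theorem \cite{ef}. The second follows the specialization method of Feigin--Stoyanovsky \cite{fs}, which is also used for shuffle algebras of quivers, see Negu\c t \cite{ne}.

\section*{List of Notations}
\[
\begin{array}{ll}
V,\ \Lambda,\ \Gamma&\text{a real vector space, a lattice, the dual lattice.}\\
S=S(V)&\text{complex polynomial functions on }V^*.\\
\widehat F&\text{the Fourier series with coefficients }F(\gamma).\\
\s,\ T_\s&\text{a rational subspace of $V$, its image in }V/\Lambda.\\
\CM,\ \CM^c&\text{the modules of Definition \ref{D:fam}.}\\
\Delta(x)&\text{the product }\prod_{a<b}(x_a-x_b).\\
\lambda',\ n(\lambda)&\text{the conjugate partition, and }\sum_j\binom{\lambda'_j}2.\\
b_\lambda(q)&\prod_j(1-q)\cdots(1-q^{m_j}),\ m_j\text{ the multiplicity of $j$ in }\lambda.\\
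\tilde H_\lambda(X;q)&\sum_\nu q^{n(\lambda)}K_{\nu\lambda}(q^{-1})s_\nu(X),\ K_{\nu\lambda}\text{ the Kostka--Foulkes polynomial.}\\
\ch M&\text{the graded Frobenius characteristic of an $\FS_n^k$-module:}\\
&\sum_{\mu,j}\dim(M_j^{\FS_\mu})\,q^j\,m_{\mu^1}(X_1)\cdots m_{\mu^k}(X_k).\\
\Exp,\ \Log&\text{the plethystic exponential and its inverse.}
\end{array}
\]

\section{Multiple Bernoulli series and factorizing families}\label{S:fam}

A function $F:\Gamma\to\C$ of polynomial growth defines a generalized function $\widehat F(v)=\sum_\gamma F(\gamma)e^{2i\pi\langle\gamma,v\rangle}$ on $V/\Lambda$. For $P\in S$ we have $\widehat{PF}=P(\partial/2i\pi)\widehat F$.

\begin{definition}\label{D:fam}
Let $\CR$ be a finite set of rational subspaces of $V$. A family $(F_\s)_{\s\in\CR}$ of functions of polynomial growth on $\Gamma$ is \emph{factorizing} if the following hold.

(F1) $F_\s$ is invariant under translation by $\Gamma\cap\s^\perp$.

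(F2) Let $\s\in\CR$ and $\xi\in\Gamma$. There is $\epsilon>0$ such that, for $N$ large and $\eta\in\Gamma$ with $|\eta|\leq\epsilon N$, either $F_\s(\eta+N\xi)$ is always $0$, or
\[
F_\s(\eta+N\xi)=R(\eta+N\xi)\,F_{\s'}(\eta).
\]
Here $\s'\in\CR$ is a fixed subspace orthogonal to $\xi$, and $R$ is a fixed polynomial divided by a product of affine forms whose linear parts do not vanish at $\xi$.

We then put
\[
\CM=\sum_{\s\in\CR}SF_\s,\qquad \CM^c=\sum_{\codim\s\geq c}SF_\s.
\]
\end{definition}

\begin{example}\label{E:list}
Let $\CR$ be the set of subspaces spanned by elements of a list $\Phi$. Put $F_\s(\gamma)=\prod_{\phi\in\Phi\cap\s}\langle\phi,\gamma\rangle^{-1}$ if no factor is singular, and $F_\s(\gamma)=0$ otherwise. In (F2), $\s'$ is spanned by the $\phi\in\Phi\cap\s$ orthogonal to $\xi$, and $R$ is the product of the other factors. We have $\widehat F_V=(2i\pi)^{|\Phi|}\CB(\Phi,\Lambda)$.
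\end{example}

\begin{example}\label{E:witten}
Let $E=\{1,\dots,k\}\times\{1,\dots,n\}$, $V=\R^E$ and $\Lambda=\Gamma=\Z^E$. A nonempty subset $B\subset E$ is \emph{balanced of rank} $r$ if it meets each set $\{i\}\times\{1,\dots,n\}$ in $r$ elements. The coordinates of $\gamma$ indexed by $B$ then form $k$ lists $\gamma_B^1,\dots,\gamma_B^k$ of length $r$. Put
\[
F_B(\gamma)=\Delta(\gamma_B^1)^{2-2g}\prod_{i=1}^k\Delta(\gamma_B^i)^{-1}
\]
if these lists have distinct entries and are permutations of one another. Put $F_B(\gamma)=0$ otherwise. For a partition $\pi$ of $E$ into balanced blocks, let
\[
F_\pi=\prod_{B\in\pi}F_B,\qquad \s_\pi=\Bigl\{v:\sum_{b\in B}v_b=0\text{ for all }B\in\pi\Bigr\}.
\]
This family is factorizing. Indeed, (F1) is clear. Given $\xi$, cut the blocks of $\pi$ along the level sets of $\xi$, to obtain a partition $\pi'$. If a block of $\pi'$ is not balanced, then $F_\pi(\eta+N\xi)=0$. Otherwise (F2) holds with $F_{\pi'}$, and $R$ collects the differences of coordinates lying in distinct blocks of $\pi'$. We write $\CM_n$ for the module of this family. It is stable under $\FS_n^k$.
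\end{example}

In both examples $\CM$ is graded: $F$ has degree $j$ if $F(N\gamma)=N^jF(\gamma)$ for all $N\geq1$. The generators are homogeneous, so the submodules $\CM^c$ are graded.

\section{A decomposition by supports}\label{S:support}

Let $(F_\s)$ be a factorizing family. A \emph{layer} is a connected component of an intersection of tori $T_\s$, the empty intersection $V/\Lambda$ included. For a layer $Y$, we denote by $Y^\circ$ the complement in $Y$ of the $T_\s$ that do not contain $Y$. Let $Z_c$ be the union of the layers of codimension at least $c$. If $Y$ has codimension $c$, then $Z_c$ coincides with $Y$ near $Y^\circ$, and $Y\setminus Y^\circ\subset Z_{c+1}$.

By (F1), $\widehat F_\s$ is the product of the $\delta$-function of $T_\s$ with a generalized function $u_\s$ on $T_\s$. Let $J_\s\subset S(\s)$ be the ideal of the $P$ such that $P(\partial/2i\pi)u_\s$ vanishes on $T_\s^\circ$.

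\begin{theorem}\label{T:support}
Let $\s\in\CR$ have codimension $c$ and let $P\in S$. Then $PF_\s\in\CM^{c+1}$ if and only if $P\in J_\s S$. Moreover
\[
\CM^c/\CM^{c+1}=\bigoplus_{\codim\s=c}(S/J_\s S)\,F_\s.
\]
\end{theorem}

The proof reads the singularities of $\widehat F$ from the behavior of $F$ along rays.

\begin{lemma}\label{L:asym}
Let $F\in\CM$ and $\xi\in\Gamma$. There are elements $G_j\in\sum_{\s\perp\xi}SF_\s$, for $j\leq j_0$, such that for every smooth function $\chi$ on $V/\Lambda$
\[
\langle\widehat F,\chi\,e^{-2i\pi N\langle\xi,\cdot\rangle}\rangle\sim\sum_{j\leq j_0}N^j\langle\widehat G_j,\chi\rangle\qquad(N\to\infty).
\]
\end{lemma}

\begin{proof}
We may assume $F=PF_\s$. The left hand side is $\sum_\eta F(\eta+N\xi)a(\eta)$, where $a(\eta)=\int\chi\,e^{2i\pi\langle\eta,\cdot\rangle}$ is rapidly decreasing. The terms with $|\eta|>\epsilon N$ contribute $O(N^{-\infty})$. To the other terms we apply (F2), with $\epsilon$ small. Expanding the inverses of the affine forms in geometric series, we get for each $m$
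\[
(PR)(\eta+N\xi)=\sum_{-m<j\leq j_0}N^jP_j(\eta)+O\bigl(N^{-m}(1+|\eta|)^{m'}\bigr),
\]
with polynomials $P_j$ and an exponent $m'$ depending on $m$. We can now restore the terms with $|\eta|>\epsilon N$, and take $G_j=P_jF_{\s'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:support}]
Let $Y$ be a layer of codimension $c$ and direction $\fy$. Choose a complement $\fc$ of $\fy$ in $V$, and identify a neighborhood of $Y$ with the product of $Y$ and a ball in $\fc$. Let $F\in\CM$ be such that $\widehat F$ is supported in $Z_c$. Near $Y^\circ$ we can write $\widehat F$ as a finite sum
\[
\widehat F=\sum_\beta u_\beta\otimes(\partial/2i\pi)^\beta\delta_0,
\]
with generalized functions $u_\beta$ on $Y^\circ$. We define the \emph{symbol} $\sigma_F(\xi)=\sum_\beta u_\beta\,\xi^\beta$, a polynomial in $\xi\in\fy^\perp=\fc^*$.

Let $\chi=\chi_0\otimes\psi$, where $\chi_0$ has compact support in $Y^\circ$, and $\psi$ has small support and equals $1$ near $0$. For $\xi\in\Gamma\cap\fy^\perp$ we have
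\begin{equation}\label{eq:symbol}
\langle\widehat F,\chi\,e^{-2i\pi N\langle\xi,\cdot\rangle}\rangle=\theta^N\langle\sigma_F(N\xi),\chi_0\rangle,
\end{equation}
where $\theta$ is the constant value of $e^{-2i\pi\langle\xi,\cdot\rangle}$ on $Y$. Choose $\xi$ so that every $\s'\in\CR$ orthogonal to $\xi$ is contained in $\fy$. Such $\xi$ are Zariski dense in $\fy^\perp$. For these $\s'$, the torus $T_{\s'}$ meets $Y^\circ$ only if $T_{\s'}=Y$. We compare (\ref{eq:symbol}) with Lemma \ref{L:asym} in two cases.

$\bullet$ Suppose that $Y$ is not one of the $T_\s$. Then all $\langle\widehat G_j,\chi\rangle$ are zero. Hence $\sigma_F=0$, and $\widehat F$ vanishes near $Y^\circ$.

$\bullet$ Suppose that $Y=T_\s$, so that $\theta=1$. Let $A$ be the space of restrictions to $Y^\circ$ of the derivatives of $u_\s$. For $P_1\in S(\s)$ and $P_2\in S(\fc)$, the symbol of $P_1P_2F_\s$ is $P_2(\xi)\,P_1(\partial/2i\pi)u_\s$. So the symbols of the elements of $SF_\s$ form the space $A\otimes S(\fc)$, and the symbol of $PF_\s$ vanishes exactly when $P\in J_\s S$. Now $\langle\widehat G_j,\chi\rangle=\langle a_j,\chi_0\rangle$, with $a_j\in A$ independent of $\chi$. Therefore each homogeneous component of $\sigma_F$ takes at $\xi$ a value in $A$. By density, all the $u_\beta$ are in $A$. Thus $\widehat F$ coincides near $Y^\circ$ with $\widehat{P_\s F_\s}$ for some $P_\s\in S$.

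It follows that the Fourier series of $F-\sum_{\codim\s=c}P_\s F_\s$ is supported in $Z_{c+1}$. By descending induction on $c$,
\[
\CM^c=\{F\in\CM:\widehat F\text{ is supported in }Z_c\}.
\]
So $F\in\CM^c$ lies in $\CM^{c+1}$ if and only if its symbols along all the $T_\s^\circ$ of codimension $c$ vanish. An element of $SF_\s$ has zero symbol along the other tori of this codimension. Both assertions follow.
\end{proof}

\begin{corollary}\label{C:list}
Let $\Phi$ span $V$. The space $\CD(\Phi)$ is graded and independent of $\Lambda$. It is the space of polynomial solutions of the operators $P(\partial)$, where $P$ runs over the polynomials such that
\[
PF_V\in\sum_{\s\neq V}SF_\s.
\]
\end{corollary}

\begin{proof}
The space $\CD(\Phi)$ is finite dimensional and stable under translation by $\Lambda$, hence under differentiation. So it is the space of polynomial solutions of its annihilator. Theorem \ref{T:support} gives the stated description of $J_V$, and shows that this ideal is homogeneous. In particular it does not matter whether we let $P$ act by $P(\partial)$ or by $P(\partial/2i\pi)$. By homogeneity, an identity between the $F_\s$ holds on $\Gamma$ if and only if it holds on $\Gamma\otimes\mathbb Q$.
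\end{proof}

\begin{example}
Take $\mathrm{SU}(3)$, $k=1$ and $m=2g-1$. Let $F_{ab}$ be $(x_a-x_b)^{-m}$, extended by zero. For $P=\sum_a\prod_{b\neq a}(x_a-x_b)^m$ we have
\[
PF_V=F_{12}-F_{13}+F_{23}.
\]
The identity is clear at regular points. Since $m$ is odd, the right hand side vanishes at the other points. Thus $P(\partial)$ annihilates all the volume polynomials.
\end{example}

\section{Specht polynomials}\label{S:specht}

The results of this section are close to known facts on Specht ideals (\cite{woo}, \cite{moy}). We prove them in the form that we need.

Let $\lambda$ be a partition of $n$ with $\ell$ parts, and let $\mathbb Y=\C[y_1,\dots,y_\ell]$. Let $\Tab_\lambda$ be the set of maps $t:\{1,\dots,n\}\to\{1,\dots,\ell\}$ taking $\lambda_r$ times the value $r$. Put $y_t=(y_{t(1)},\dots,y_{t(n)})$. The points of this form fill the \emph{flats of type} $\lambda$ in $\C^n$. A polynomial $P(x_1,\dots,x_n)$ defines an element $t\mapsto P(y_t)$ of $\mathbb Y^{\Tab_\lambda}$.

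A set partition $\rho$ of $\{1,\dots,n\}$ has \emph{shape} $\lambda$ if the sizes of its blocks are $\lambda'_1,\lambda'_2,\dots$. Its \emph{Specht polynomial} is $\Delta_\rho=\prod_{C\in\rho}\Delta(x_C)$. We also put
\[
\delta_\lambda=\prod_j\Delta(y_1,\dots,y_{\lambda'_j})^2=\prod_{r<s}(y_r-y_s)^{2\min(\lambda_r,\lambda_s)},\qquad\deg\delta_\lambda=2n(\lambda).
\]

\begin{lemma}\label{L:GR}
Let $\rho$ have shape $\lambda$, and let $t\in\Tab_\nu$ be injective on each block of $\rho$. Then $\nu\leq\lambda$ in the dominance order. If $\nu=\lambda$, then $t(C)=\{1,\dots,|C|\}$ for each block $C$.
\end{lemma}

\begin{proof}
For each $p$ we have
\[
\nu_1+\dots+\nu_p=\sum_C|t(C)\cap[1,p]|\leq\sum_C\min(|C|,p)=\lambda_1+\dots+\lambda_p.
\]
If $\nu=\lambda$, there is equality for every $C$ and every $p$.
\end{proof}

Let $R_\lambda\subset\mathbb Y^{\Tab_\lambda}$ be the $\mathbb Y$-algebra generated by $x_1,\dots,x_n$. Let $L_\lambda$ be the $R_\lambda$-module generated by the Specht polynomials of shape $\lambda$. On $\C(y)^{\Tab_\lambda}$ consider the pairing
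\[
(F,G)=\delta_\lambda^{-1}\sum_tF(t)G(t).
\]

\begin{proposition}\label{P:dual}
The $\mathbb Y$-modules $L_\lambda$ and $R_\lambda$ are free, and
\[
L_\lambda=\{F\in\C(y)^{\Tab_\lambda}:(F,R_\lambda)\subset\mathbb Y\}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{L:GR}, the sum $\sum_t\Delta_\rho(y_t)G(y_t)$ is a sum over the permutations of the blocks of $\rho$. It equals the product of $\Delta_\rho$ and an antisymmetrization of $G$, both evaluated at one point $y_t$. It is thus divisible by $\delta_\lambda$, so that $(L_\lambda,R_\lambda)\subset\mathbb Y$.

We construct a total order on $\Tab_\lambda$ and homogeneous elements $F_t\in L_\lambda$, $G_t\in R_\lambda$, with
\[
F_t(t')=0\ \text{ for }t'>t,\qquad G_t(t')=0\ \text{ for }t'<t,\qquad F_t(t)G_t(t)=\pm\delta_\lambda.
\]
Each $F_t$ will be the product of a Specht polynomial and linear forms. We use induction on $n$, allowing parts equal to zero and renumbering the rows so that the parts decrease.

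Let $t(n)=i$, and let $h$ be the number of parts that are at least $\lambda_i$. Let $\bar\lambda$ be obtained by decreasing $\lambda_i$ by one, and let $\bar t\in\Tab_{\bar\lambda}$ be the restriction of $t$. We order $\Tab_\lambda$ first by $t(n)$, then by $\bar t$. Write $F_{\bar t}=G'\Delta_{\bar\rho}$. The set partition $\bar\rho$ has a block $C$ of size $h-1$, empty if $h=1$. Adding $n$ to $C$ gives a set partition $\rho$ of shape $\lambda$. Put
\[
G_t=G_{\bar t}\prod_{r<i}(x_n-y_r),\qquad F_t=G'\Delta_\rho\prod_{i<r\leq h}(x_n-y_r).
\]
Then $G_t(t')=0$ if $t'(n)<i$. Also $F_t(t')=0$ if $t'(n)>i$; for $t'(n)>h$ this is Lemma \ref{L:GR}. Suppose that $t'(n)=i$. If $\Delta_{\bar\rho}$ does not vanish at $\bar t'$, then $t'(C)=\{1,\dots,h\}\setminus\{i\}$, by the same lemma. Hence in all cases
\[
\Delta_\rho(t')=\pm\Delta_{\bar\rho}(\bar t')\prod_{r\leq h,\ r\neq i}(y_i-y_r).
\]
The vanishing properties follow by induction. So does the last property, because $\delta_\lambda/\delta_{\bar\lambda}=\prod_{r\leq h,\,r\neq i}(y_i-y_r)^2$.

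The matrix $(F_t,G_{t'})$ has entries in $\mathbb Y$, and is triangular with diagonal entries $\pm1$. So the $\mathbb Y$-modules $L'$ and $R'$ spanned by the $F_t$ and by the $G_t$ are dual to each other. Since $L'\subset L_\lambda$, $R'\subset R_\lambda$ and $(L_\lambda,R_\lambda)\subset\mathbb Y$, both inclusions are equalities.
\end{proof}

We recall the theorem of Garsia and Procesi \cite{gp}. Specialize the $y_r$ to distinct numbers, and filter the functions on the finite set $\{y_t\}$ by the degree in $x$. The associated graded $\FS_n$-module has characteristic $\tilde H_\lambda(X;q)$. As $R_\lambda$ is graded and free, this module is $R_\lambda/(y_1,\dots,y_\ell)$. By duality,
\begin{equation}\label{eq:chL}
\ch L_\lambda=q^{2n(\lambda)}\tilde H_\lambda(X;q^{-1})/(1-q)^\ell.
\end{equation}

Let $W_\lambda$ be the group of permutations of the rows of equal length. It acts on $\C(y)^{\Tab_\lambda^k}$, through the variables and the indices simultaneously. Polynomials in $k$ sets of variables $x^1,\dots,x^k$ define invariant elements. Let $L_\lambda^{(k)}$ be the $\C[x^1,\dots,x^k]$-module generated by the products $\Delta_{\rho^1}(x^1)\cdots\Delta_{\rho^k}(x^k)$, with all $\rho^i$ of shape $\lambda$.

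\begin{proposition}\label{P:Lk}
The module $L_\lambda^{(k)}$ is the space of $W_\lambda$-invariants in $L_\lambda\otimes_{\mathbb Y}\cdots\otimes_{\mathbb Y}L_\lambda$, and
\[
\ch L^{(k)}_\lambda=\frac{q^{2kn(\lambda)}}{b_\lambda(q)}\prod_{i=1}^k\tilde H_\lambda(X_i;q^{-1}).
\]
\end{proposition}

\begin{proof}
The algebra $\mathbb Y^{W_\lambda}$ is generated by the symmetric polynomials $f(y_1,\dots,y_{\lambda'_j})$, $j\geq1$. By Lemma \ref{L:GR}, $f(y_1,\dots,y_{\lambda'_j})\Delta_\rho=f(x_C)\Delta_\rho$ for a block $C$ of size $\lambda'_j$. So $L^{(k)}_\lambda$ is a $\mathbb Y^{W_\lambda}$-module. It generates $L_\lambda^{\otimes k}$ over $\mathbb Y$, and the first assertion follows by averaging.

The surjection $\mathbb Y\otimes_{\mathbb Y^{W_\lambda}}L^{(k)}_\lambda\to L_\lambda^{\otimes k}$ is injective over the field of fractions, by Galois descent. Its source is torsion free, because $\mathbb Y$ is free over $\mathbb Y^{W_\lambda}$. It is therefore an isomorphism. We conclude by (\ref{eq:chL}), since the Hilbert series of $\mathbb Y^{W_\lambda}$ is $1/b_\lambda(q)$.
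\end{proof}

We fix a total order $\prec$ on the partitions of $n$ that refines the dominance order.

\begin{lemma}\label{L:div}
Let $\Theta$ be a symmetric polynomial vanishing on the flats of type $\nu$ for all $\nu\succ\lambda$. Then $\Theta(y_t)$, for $t\in\Tab_\lambda$, is divisible by $\delta_\lambda$.
\end{lemma}

\begin{proof}
Let $I_\lambda\subset\C[x]$ be the ideal of all polynomials vanishing on these flats. The ideals $I_\lambda$ filter $\C[x]$, and the quotient at $\lambda$ is the image of $I_\lambda$ in $\mathbb Y^{\Tab_\lambda}$. By Lemma \ref{L:GR} this image contains $L_\lambda^{(1)}$. In terms of Hall--Littlewood functions, $\ch L_\lambda^{(1)}=q^{n(\lambda)}P_\lambda[X/(1-q);q]$. We have $\sum_{|\lambda|=n}q^{n(\lambda)}P_\lambda=h_n$ (\cite[Ch.~III]{mac}), and so
\[
\sum_\lambda\ch L_\lambda^{(1)}=h_n[X/(1-q)]=\ch\C[x].
\]
The image of $I_\lambda$ is therefore equal to $L_\lambda^{(1)}$. By Proposition \ref{P:dual}, $(\Theta,1)\in\mathbb Y$. This is the assertion, since $\Theta(y_t)$ does not depend on $t$.
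\end{proof}

\section{Witten's volume polynomials}\label{S:witten}

We return to Example \ref{E:witten} and compute $\ch\CM_n$ twice. Put $\CM_0=\C$, $\CA_n=S(\ft^k)/J_n$ and $m_n=(2g-2+k)\binom n2$. The function $F_E$ has degree $-m_n$, and it transforms under $\FS_n^k$ by the sign character.

\begin{proposition}\label{P:exp}
The ideal $J_n$ is homogeneous, and
\[
\sum_{n\geq0}\ch\CM_n=\Exp\Bigl(\frac1{1-q}\sum_{n\geq1}q^{-m_n}\ch(\CA_n\otimes\sgn)\Bigr).
\]
\end{proposition}

\begin{proof}
Consider first the partition with the single block $E$. Its subspace $\s$ is the direct sum of $\ft^k$ and the space of vectors $(c_1\mathbf 1,\dots,c_k\mathbf 1)$ with $\sum c_i=0$. The function $u_\s$ is constant along the second summand. Comparing Fourier coefficients, we see that it equals $(2i\pi)^{m_n}\CW$ on the first. It is polynomial outside the walls $\sum_{b\in B}v_b\in\Z$, where $B\neq E$ is balanced, that is, on $T_\s^\circ$. By Theorem \ref{T:support}, $J_\s$ is homogeneous. Hence so is $J_n$, and $S(\s)/J_\s=\CA_n$. Using the invariant complement $\R\mathbf 1$ of $\s$, we get
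\[
(S/J_\s S)F_E\simeq\CA_n\otimes\sgn\otimes\,\C[p],
\]
with $p$ invariant of degree $1$ and the degrees shifted by $-m_n$. This construction applies to any balanced set $B$ in place of $E$. We denote the resulting space by $\mathcal P(B)$.

For a general $\pi$, the function $u_{\s_\pi}$ is the product of the functions attached to the blocks. It is locally polynomial on the product of their regular sets, in which $T^\circ_{\s_\pi}$ is dense. Hence $(S/J_{\s_\pi}S)F_\pi=\bigotimes_{B\in\pi}\mathcal P(B)$. By Theorem \ref{T:support},
\[
\operatorname{gr}\CM_n=\bigoplus_\pi\bigotimes_{B\in\pi}\mathcal P(B),
\]
compatibly with the grading and with $\FS_n^k$. The characteristic of such a sum over set partitions is the plethystic exponential of the characteristic of $\mathcal P$.
\end{proof}

\begin{proposition}\label{P:HL}
We have
\[
\ch\CM_n=\sum_{|\lambda|=n}\frac{q^{(2-2g)n(\lambda)}}{b_\lambda(q)}\prod_{i=1}^k\tilde H_\lambda(X_i;q^{-1}).
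\]
\end{proposition}

\begin{proof}
An element $F\in\CM_n$ vanishes outside the points $(y_{t^1},\dots,y_{t^k})$, where $\bt=(t^1,\dots,t^k)\in\Tab_\lambda^k$ for some $\lambda$ and the $y_r$ are distinct integers. For fixed $\bt$ its value is a rational function of $y$. We obtain a $W_\lambda$-invariant element $\res_\lambda F$ of $\C(y)^{\Tab_\lambda^k}$. Let $\CM_{\preceq\lambda}$ be the submodule where $\res_\nu F=0$ for all $\nu\succ\lambda$. These submodules filter $\CM_n$, with quotients $\res_\lambda\CM_{\preceq\lambda}$. By Proposition \ref{P:Lk}, it is enough to prove
\begin{equation}\label{eq:gr}
\res_\lambda\CM_{\preceq\lambda}=\delta_\lambda^{1-g-k}L_\lambda^{(k)}.
\end{equation}

Let $\rho^1,\dots,\rho^k$ have shape $\lambda$. Matching their blocks of equal size gives a partition $\pi$ of $E$ into balanced blocks. By Lemma \ref{L:GR}, $F_\pi\in\CM_{\preceq\lambda}$. The same lemma shows that, when $\Delta_{\rho^i}(y_{t^i})\neq0$ for all $i$, the $k$ lists of each block take the same values, and $\Delta_{\rho^i}(y_{t^i})^2=\delta_\lambda$. Therefore
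\[
\res_\lambda F_\pi=\delta_\lambda^{1-g-k}\,\Delta_{\rho^1}\cdots\Delta_{\rho^k}.
\]
This proves the inclusion $\supset$ in (\ref{eq:gr}).

For the other inclusion we use Proposition \ref{P:Lk} and the $k$-th tensor power of the duality of Proposition \ref{P:dual}. Since $\CM_{\preceq\lambda}$ is an $S$-module, it suffices to show that
\begin{equation}\label{eq:pol}
\delta_\lambda^{g-1}\sum_{\bt\in\Tab_\lambda^k}\res_\lambda F(\bt)\in\mathbb Y\qquad\text{for }F\in\CM_{\preceq\lambda}.
\end{equation}

We compute the sum for $F=PF_\pi$, with any $P$ and any $\pi$. A term is nonzero only if, for each block $B$, the maps $t^i$ are injective on $B$ and have the same image $A_B$. Each $r$ then belongs to exactly $\lambda_r$ of the sets $A_B$. Fix these sets. The sum of $P/\prod_{B,i}\Delta(x_B^i)$ over the permutations of all the lists $x^i_B$ is a polynomial, symmetric in each list. Setting $x_B^1=\dots=x_B^k=z_B$, we get a polynomial $\bar P((z_B)_B)$, and
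\begin{equation}\label{eq:sum}
\sum_\bt\res_\lambda(PF_\pi)(\bt)=\sum_{(A_B)}\bar P\bigl((y_{A_B})_B\bigr)\prod_B\Delta(y_{A_B})^{2-2g}.
\end{equation}

$\bullet$ Suppose $g\geq1$. At most $\min(\lambda_r,\lambda_s)$ of the sets $A_B$ contain both $r$ and $s$. So $\prod_B\Delta(y_{A_B})^2$ divides $\delta_\lambda$, and (\ref{eq:pol}) holds term by term.

$\bullet$ Suppose $g=0$. Define a symmetric polynomial in $z_1,\dots,z_n$ by
\[
\Theta=\sum_{(C_B)}\bar P\bigl((z_{C_B})_B\bigr)\prod_B\Delta(z_{C_B})^2,
\]
where $(C_B)$ runs over the decompositions of $\{1,\dots,n\}$ with $|C_B|$ equal to the rank of $B$. At a point $y_t$ of any type $\nu$, only the decompositions with $t$ injective on each $C_B$ contribute. Each family $(A_B)$ arises from $\prod_r\nu_r!$ of them. So $\Theta(y_t)$ is $\prod_r\nu_r!$ times the sum (\ref{eq:sum}) for $\nu$. Now write $F\in\CM_{\preceq\lambda}$ as a sum of terms $PF_\pi$, and add the corresponding polynomials $\Theta$. The result vanishes on the flats of type $\nu\succ\lambda$, and Lemma \ref{L:div} gives (\ref{eq:pol}).
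\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
As in Corollary \ref{C:list}, $\CD_n$ is the space of polynomial solutions of $J_n$. It is thus graded, and dual to $\CA_n$. Hence
\[
\ch(\CA_n\otimes\sgn)=\sum_{\mu,j}\dim(\CD_n^\mu)_j\,q^jm_\mu,\qquad m_\mu=\prod_im_{\mu^i}(X_i).
\]
The Kac polynomials of comet-shaped quivers are given by the following form of Hua's formula, proved in \cite{hlrv2}:
\[
\sum_\mu A_\mu(Q)\,m_\mu=(Q-1)\Log\sum_\lambda\frac{Q^{(g-1)(2n(\lambda)+|\lambda|)}}{b_\lambda(Q^{-1})}\prod_{i=1}^k\tilde H_\lambda(X_i;Q).
\]
Put $Q=q^{-1}$. By Proposition \ref{P:HL}, the series under $\Log$ is $\sum_nq^{(1-g)n}\ch\CM_n$. Multiplying the terms of rank $n$ by $q^{(1-g)n}$ commutes with $\Log$. Proposition \ref{P:exp} then gives
\[
\sum_{|\mu^i|=n}A_\mu(q^{-1})\,m_\mu=q^{-1+(1-g)n-m_n}\ch(\CA_n\otimes\sgn).
\]
Finally, $1+(g-1)n+m_n=d$.
\end{proof}

\begin{example}
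For $n=2$ and $k=1$, the space $\CD_2$ consists of the polynomials in one variable of degree at most $2g-1$. The odd ones give $A_{(2)}(q)=q^{2g-1}+q^{2g+1}+\dots+q^{4g-3}$. For $n=2$, $g=0$ and $k=4$, the volume is piecewise affine in four variables. Its pieces span all affine functions, and we recover the Kac polynomial $q+4$ of the minimal imaginary root of $\tilde D_4$.
\end{example}

\begin{example}
For $n=3$ and $k=1$, the dimension of $\CD_3$ is $6g(2g-1)$. The dimensions of the homogeneous components are $1,2,2,1$ for $g=1$, and $1,2,3,4,5,6,6,5,3,1$ for $g=2$.
\end{example}

\section{The affine case}\label{S:affine}

Consider a quiver with set of vertices $I$ and with $g_i$ loops at the vertex $i$. The notation $i\to j$ will run over the arrows that are not loops. Let $\mathbf n=(n_i)$ be a nonzero dimension vector. Let $E$ be the disjoint union of sets $E_i$ with $n_i$ elements, and let $\Gamma=\Z^E$. Choose real numbers $z_i$, distinct modulo $\Z$, and let $z\in\R^E$ be equal to $z_i$ on $E_i$.

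For a nonempty subset $B\subset E$, put $B_i=B\cap E_i$. Writing $x=\gamma+z$, we define
\[
F_B(\gamma)=\prod_i\Delta(x_{B_i})^{1-2g_i}\prod_{i\to j}\ \prod_{a\in B_i,\,b\in B_j}(x_a-x_b)^{-1}
\]
if the $x_a$, $a\in B$, are distinct, and $F_B(\gamma)=0$ otherwise. On the hyperplane $\sum v_a=0$, consider the series
\[
\Eis(v)=\sum_{\gamma\in\Z^E/\Z\mathbf 1}F_E(\gamma)\,e^{2i\pi\langle\gamma+z,v\rangle}.
\]
It is obtained by differentiating the product of $e^{2i\pi\langle z,v\rangle}$ and an affine multiple Bernoulli series, attached to the forms $x_a-x_b$ with a large multiplicity. By \cite[\S8]{bv}, it is an exponential polynomial on each component of the complement of the walls $\sum_{a\in B}v_a\in\Z$, $\emptyset\neq B\neq E$. Let $\CD_{\mathbf n}$ be the span of these pieces, and let $\CD_{\mathbf n}^{\mathrm{alt}}$ be its alternating part under $\prod_i\FS_{n_i}$.

\begin{theorem}\label{T:quiver}
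The space $\CD_{\mathbf n}$ is a finite dimensional graded space of polynomials, independent of $z$. If $A_{\mathbf n}(q)$ is the Kac polynomial of the quiver, then
\[
\sum_j\dim(\CD^{\mathrm{alt}}_{\mathbf n})_j\,q^j=q^dA_{\mathbf n}(q^{-1}),
\]
where $d=1+\sum_i\bigl((g_i-1)n_i^2+\binom{n_i}2\bigr)+\sum_{i\to j}n_in_j$. In particular, the coefficients of $A_{\mathbf n}$ are nonnegative.
\end{theorem}

\begin{proof}
Define $F_\pi$ and $\s_\pi$ as in Example \ref{E:witten}, for all set partitions $\pi$ of $E$. The same argument shows that the family is factorizing. Let $\CM_{\mathbf n}$ be its module.

Let $\lambda=(\lambda^i)$ be a family of partitions with $|\lambda^i|=n_i$. Consider the points $x$ whose coordinates in $E_i$ take distinct values $y^i_r\in z_i+\Z$ with multiplicities $\lambda^i_r$. At these points $F\in\CM_{\mathbf n}$ is given by rational functions of the $y^i_r$, which form an element $\res_\lambda F$ indexed by $\prod_i\Tab_{\lambda^i}$. We grade $\CM_{\mathbf n}$ by the homogeneity of these functions, and $S$ by the degree in $x$. The graded module obtained in this way does not depend on $z$.

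By Theorem \ref{T:support}, the annihilator $J$ of the pieces of $\Eis$ is homogeneous and independent of $z$. A lattice translation multiplies $\Eis$ by a constant, and there are finitely many topes modulo the lattice. So $J$ has finite codimension, and contains all homogeneous polynomials of large degree. The pieces are thus polynomials. Their span is stable under translations, so it is the space of solutions of $J$. This proves the first assertion.

Let $\CA_{\mathbf n}$ be the dual of $\CD_{\mathbf n}$, and let $-m_{\mathbf n}$ be the degree of $F_E$. The proof of Proposition \ref{P:exp} applies without change, with one set of variables $X_i$ for each vertex. It gives
\begin{equation}\label{eq:expq}
\sum_{\mathbf n}\ch\CM_{\mathbf n}=\Exp\Bigl(\frac1{1-q}\sum_{\mathbf n\neq0}q^{-m_{\mathbf n}}\ch(\CA_{\mathbf n}\otimes\sgn)\Bigr).
\end{equation}

We now order the families $\lambda$ lexicographically, using $\prec$ in each component, and put
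\[
\epsilon_\lambda=\prod_{i\to j}\prod_{r,s}(y^i_r-y^j_s)^{\min(\lambda^i_r,\lambda^j_s)}.
\]
Its degree is $\sum_{i\to j}\langle\lambda^i,\lambda^j\rangle$, where $\langle\lambda,\nu\rangle=\sum_p\lambda'_p\nu'_p$. We claim that
\begin{equation}\label{eq:grq}
\res_\lambda\CM_{\preceq\lambda}=\epsilon_\lambda^{-1}\bigotimes_i\delta_{\lambda^i}^{-g_i}L^{(1)}_{\lambda^i}.
\end{equation}
Given set partitions $\rho^i$ of shape $\lambda^i$, let the $p$-th block of $\pi$ be the union of their $p$-th largest blocks. By Lemma \ref{L:GR}, $F_\pi\in\CM_{\preceq\lambda}$ and $\res_\lambda F_\pi=\epsilon_\lambda^{-1}\prod_i\delta_{\lambda^i}^{-g_i}\Delta_{\rho^i}$. This gives the inclusion $\supset$.

For the other inclusion, by duality, we must show that
\[
\Sigma=\epsilon_\lambda\prod_i\delta_{\lambda^i}^{g_i-1}\sum_\bt\res_\lambda F(\bt)
\]
is a polynomial for $F\in\CM_{\preceq\lambda}$. Formula (\ref{eq:sum}) holds with one set $A^i_B$ for each block and each vertex, and with the additional factors $(y^i_r-y^j_s)^{-1}$ for $i\to j$, $r\in A^i_B$, $s\in A^j_B$. For a given arrow, such a factor occurs in at most $\min(\lambda^i_r,\lambda^j_s)$ blocks, so it is cancelled by $\epsilon_\lambda$. The poles coming from a vertex with $g_i\geq1$ are cancelled by $\delta_{\lambda^i}^{g_i-1}$, as before.

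The only possible poles of $\Sigma$ are now the hyperplanes $y^i_r=y^i_s$ with $g_i=0$. Fix such a vertex $i$, fix $\lambda^j$ for $j\neq i$, and work over the field of rational functions of the $y^j_s$, $j\neq i$. Form $\Theta$ as in the proof of Proposition \ref{P:HL}, in variables $\zeta_1,\dots,\zeta_{n_i}$ attached to $i$, keeping the sums over the $A^j_B$ for $j\neq i$. It is a symmetric rational function, and becomes a polynomial after multiplication by a power of $\prod_{a}\prod_{j\neq i,\,s}(\zeta_a-y^j_s)$. It vanishes on the flats of type $\nu\succ\lambda^i$, because replacing $\lambda^i$ by $\nu$ increases $\lambda$. By Lemma \ref{L:div}, $\Sigma$ has no pole along $y^i_r=y^i_s$. This proves (\ref{eq:grq}).

Specialize each $X_i$ to a single variable $T_i$. This amounts to taking invariants under the symmetric groups, and sends $\tilde H_{\lambda^i}(X_i;q^{-1})$ to $T_i^{|\lambda^i|}$. By (\ref{eq:grq}), the left hand side of (\ref{eq:expq}) becomes
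\[
\sum_\lambda q^{-\sum_{i\to j}\langle\lambda^i,\lambda^j\rangle}\prod_i\frac{q^{(2-2g_i)n(\lambda^i)}}{b_{\lambda^i}(q)}\,T_i^{|\lambda^i|}.
\]
Hua's formula \cite{hua} states that
\[
\sum_{\mathbf n\neq0}A_{\mathbf n}(Q)T^{\mathbf n}=(Q-1)\Log\sum_\lambda Q^{\sum_{i\to j}\langle\lambda^i,\lambda^j\rangle}\prod_i\frac{Q^{(g_i-1)\langle\lambda^i,\lambda^i\rangle}}{b_{\lambda^i}(Q^{-1})}\,T_i^{|\lambda^i|}.
\]
We have $\langle\lambda,\lambda\rangle=2n(\lambda)+|\lambda|$. So the two sums over $\lambda$ agree for $Q=q^{-1}$, after replacing $T_i$ by $q^{1-g_i}T_i$ in the first. We conclude as for Theorem \ref{T:main}, since $d=1+\sum_i(g_i-1)n_i+m_{\mathbf n}$.
\end{proof}

\begin{example}
Take two vertices joined by $m\geq1$ arrows, and $\mathbf n=(1,1)$. The series is $\sum_{p\in\Z}e^{2i\pi(p+z)t}/(p+z)^m$, with $z\notin\Z$. Its pieces span the polynomials in $t$ of degree at most $m-1$, and $A_{\mathbf n}(q)=1+q+\dots+q^{m-1}$.
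\end{example}

\section{Character varieties}\label{S:char}

We keep the notation of the introduction. An element $v\in\ft_\C^k$ is \emph{generic} if each $\exp(2i\pi v^i)$ has distinct eigenvalues and $\sum_{b\in B}v_b\notin\Z$ for every balanced $B\neq E$. Then
\[
X(v)=\Bigl\{(A_j,B_j,C_i):\prod_{j=1}^g[A_j,B_j]\prod_{i=1}^kC_i=1,\ C_i\sim\exp(2i\pi v^i)\Bigr\}\big/\mathrm{PGL}_n(\C)
\]
is empty, or smooth and affine of dimension $2d$ (\cite{hlrv1}). These varieties form a smooth algebraic family over an open subset of the torus of eigenvalues. By \cite{ve}, the family is topologically locally trivial over a dense Zariski open subset. This is the open set of Theorem \ref{T:char}. Let $\CU\subset\ft^k_\C$ be its inverse image. It is connected, and its real points are dense in $\ft^k$.

We use the following known results.

$\bullet$ The form $\omega$ depends holomorphically on $v$. For real $v$,it restricts on $N(v)$ to a fixed nonzero multiple of the Atiyah--Bott--Goldman form (\cite{ghjw}).

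$\bullet$ For real generic $v$, we have $\int_{N(v)}\omega^d=\pm c\,\CW(v)$, with a constant $c\neq0$ and a locally constant sign (\cite{wi}, \cite{amw}). The passage from $\mathrm{SU}(n)$ to $\mathrm U(n)$ only changes $c$, because $N(v)$ is the quotient by a finite group of the product of the $\mathrm{SU}(n)$ moduli space with $\mathrm U(1)^{2g}$. Near a real generic $v_0$, the class of $\omega$ on $N(v)\simeq N(v_0)$ is $[\omega_{v_0}]+c'\kappa(v-v_0)$, with $c'\neq0$ (\cite{je}).

$\bullet$ The cohomology of $X=X(v)$ has only even weights. For all $m\geq0$ and $j$, there is a curious hard Lefschetz isomorphism $\operatorname{Gr}^W_{2d-2m}H^j_c(X)\simeq\operatorname{Gr}^W_{2d+2m}H_c^{j+2m}(X)$ (\cite{me3}).

$\bullet$ Let $\mathbb H(z,w)$ be the function of \cite{hlrv1} attached to $\mu=((1^n),\dots,(1^n))$. It is a polynomial (\cite{me1}), invariant under $(z,w)\mapsto(w,z)$ and $(z,w)\mapsto(-z,-w)$. We have $\mathbb H(0,\sqrt q)=A_\mu(q)$ by \cite{hlrv2}, and $\sum_j\dim H^j_c(X)\,t^j=t^{2d}\,\mathbb H(-1,t)$ by \cite{me2}.

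\begin{lemma}\label{L:dim}
We have $\dim PH(X)\leq\dim H_{2d}(X)=\dim\CD_n$.
\end{lemma}

\begin{proof}
By Poincar\'e duality and Theorem \ref{T:main},
\[
\dim H_{2d}(X)=\dim H_c^{2d}(X)=\mathbb H(-1,0)=\mathbb H(0,1)=A_\mu(1)=\dim\CD_n.
\]
As $X$ is affine, $W_jH^j$ vanishes unless $j=2d-2m$ with $m\geq0$. For such $j$, it is dual to $\operatorname{Gr}^W_{2d+2m}H_c^{2d+2m}(X)$, which is isomorphic to $\operatorname{Gr}^W_{2d-2m}H_c^{2d}(X)$. Summing over $m$ gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:char}]
(a) The line bundles $L^i_a\otimes(L^i_b)^{-1}$ are defined on the whole family. So the kernel $K$ of $\kappa$ is the same for all $v\in\CU$. Let $K'$ be the ideal of the $P$ such that $\kappa(P)$ vanishes on $N(v)$ for all real generic $v$. The spaces $N(v)$ form a locally trivial family over the real generic locus, in which the points of $\CU$ are dense. Hence $K\subset K'$.

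For $P$ homogeneous of degree $j$, the variation of the class of $\omega$ gives
\[
P(\partial_v)\int_{N(v)}e^\omega=c'^j\int_{N(v)}\kappa(P)\,e^\omega.
\]
By Witten's formula, $K'\subset J_n$. Using Lemma \ref{L:dim}, we obtain
\[
\dim\CD_n=\dim S(\ft^k)/J_n\leq\dim S(\ft^k)/K\leq\dim PH(X)\leq\dim\CD_n.
\]
All these numbers are equal. So $K=K'=J_n$, and the image of $\kappa$ is $PH(X)$.

(b) Fix $v_0\in\CU$. To $Z\in H_{2d}(X(v_0),\C)$ we associate the germ at $v_0$ of the holomorphic function $v\mapsto\int_{Z_v}\omega^d$, where $Z_v$ is the parallel transport of $Z$. This map is linear.

Let $\tau$ be a tope and let $v'\in\tau\cap\CU$. At the real points near $v'$, the period of $N(v')$ is $\pm c$ times the polynomial piece of $\CW$ on $\tau$. It is therefore equal to this polynomial in a complex neighborhood of $v'$. Transport $N(v')$ to $v_0$ along a path in $\CU$. By analytic continuation, the period of the resulting class is the same polynomial.

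The periods of the transported cycles thus span $\CD_n$. Since $\dim\CD_n=\dim H_{2d}(X(v_0))$, these cycles span the homology, and the period map is an isomorphism onto $\CD_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amw}{\bf Alekseev A., Meinrenken E. and Woodward C.}, {\em Duistermaat--Heckman measures and moduli spaces of flat bundles over surfaces.} Geom. Funct. Anal. {\bf 12} (2002), 1--31.

\bibitem{bv}{\bf Boysal A. and Vergne M.}, {\em Multiple Bernoulli series, an Euler-MacLaurin formula, and wall crossings.} Ann. Inst. Fourier {\bf 62} (2012), 821--858. Section numbers refer to the arXiv version.

\bibitem{brv}{\bf Brion M. and Vergne M.}, {\em Arrangement of hyperplanes I.} Ann. Sci. \'Ec. Norm. Sup. {\bf 32} (1999), 715--741.

\bibitem{cbvdb}{\bf Crawley-Boevey W. and Van den Bergh M.}, {\em Absolutely indecomposable representations and Kac--Moody Lie algebras.} Invent. Math. {\bf 155} (2004), 537--559.

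\bibitem{dm}{\bf Dahmen W. and Micchelli C.}, {\em On the local linear independence of translates of a box spline.} Studia Math. {\bf 82} (1985), 243--263.

\bibitem{dav}{\bf Davison B.}, {\em Purity of critical cohomology and Kac's conjecture.} Math. Res. Lett. {\bf 25} (2018), 469--488.

\bibitem{dp}{\bf De Concini C. and Procesi C.}, {\em Topics in hyperplane arrangements, polytopes and box-splines.} Springer, 2011.

\bibitem{ek}{\bf Earl R. and Kirwan F.}, {\em The Pontryagin rings of moduli spaces of arbitrary rank holomorphic bundles over a Riemann surface.} J. London Math. Soc. {\bf 60} (1999), 835--846.

\bibitem{ef}{\bf Efimov A.}, {\em Cohomological Hall algebra of a symmetric quiver.} Compos. Math. {\bf 148} (2012), 1133--1146.

\bibitem{fs}{\bf Feigin B. and Stoyanovsky A.}, {\em Functional models for representations of current algebras and semi-infinite Schubert cells.} Funct. Anal. Appl. {\bf 28} (1994), 55--72.

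\bibitem{gp}{\bf Garsia A. and Procesi C.}, {\em On certain graded $S_n$-modules and the $q$-Kostka polynomials.} Adv. Math. {\bf 94} (1992), 82--138.

\bibitem{ghjw}{\bf Guruprasad K., Huebschmann J., Jeffrey L. and Weinstein A.}, {\em Group systems, groupoids, and moduli spaces of parabolic bundles.} Duke Math. J. {\bf 89} (1997), 377--412.

\bibitem{hlrv1}{\bf Hausel T., Letellier E. and Rodriguez-Villegas F.}, {\em Arithmetic harmonic analysis on character and quiver varieties.} Duke Math. J. {\bf 160} (2011), 323--400.

\bibitem{hlrv2}{\bf Hausel T., Letellier E. and Rodriguez-Villegas F.}, {\em Arithmetic harmonic analysis on character and quiver varieties II.} Adv. Math. {\bf 234} (2013), 85--128.

\bibitem{hlrv3}{\bf Hausel T., Letellier E. and Rodriguez-Villegas F.}, {\em Positivity for Kac polynomials and DT-invariants of quivers.} Ann. of Math. {\bf 177} (2013), 1147--1168.

\bibitem{hs}{\bf Hausel T. and Sturmfels B.}, {\em Toric hyperK\"ahler varieties.} Doc. Math. {\bf 7} (2002), 495--534.

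\bibitem{hua}{\bf Hua J.}, {\em Counting representations of quivers over finite fields.} J. Algebra {\bf 226} (2000), 1011--1033.

\bibitem{je}{\bf Jeffrey L.}, {\em Extended moduli spaces of flat connections on Riemann surfaces.} Math. Ann. {\bf 298} (1994), 667--692.

\bibitem{kac}{\bf Kac V.}, {\em Root systems, representations of quivers and invariant theory.} Lecture Notes in Math. {\bf 996} (1983), 74--108.

\bibitem{mac}{\bf Macdonald I.G.}, {\em Symmetric functions and Hall polynomials.} Second edition, Oxford University Press, 1995.

\bibitem{mn}{\bf McGerty K. and Nevins T.}, {\em The pure cohomology of multiplicative quiver varieties.} Selecta Math. {\bf 27} (2021).

\bibitem{me1}{\bf Mellit A.}, {\em Integrality of Hausel--Letellier--Villegas kernels.} Duke Math. J. {\bf 167} (2018), 3171--3205.

\bibitem{me2}{\bf Mellit A.}, {\em Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers.} Ann. of Math. {\bf 192} (2020), 165--228.

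\bibitem{me3}{\bf Mellit A.}, {\em Toric stratifications of character varieties.} Publ. Math. IH\'ES (2025); arXiv:1905.10685.

\bibitem{moz}{\bf Mozgovoy S.}, {\em Motivic Donaldson--Thomas invariants and the Kac conjecture.} Compos. Math. {\bf 149} (2013), 495--504.

\bibitem{moy}{\bf Murai S., Ohsugi H. and Yanagawa K.}, {\em A note on the reducedness and Gr\"obner bases of Specht ideals.} Comm. Algebra {\bf 50} (2022).

\bibitem{ne}{\bf Negu\c t A.}, {\em Shuffle algebras for quivers and $R$-matrices.} J. Inst. Math. Jussieu {\bf 22} (2023).

\bibitem{sv}{\bf Schiffmann O. and Vasserot E.}, {\em On the pure part of the cohomology of character varieties.} arXiv:2611.18560.

\bibitem{sze}{\bf Szenes A.}, {\em Iterated residues and multiple Bernoulli polynomials.} Int. Math. Res. Not. (1998), no.~18, 937--956.

\bibitem{ve}{\bf Verdier J.-L.}, {\em Stratifications de Whitney et th\'eor\`eme de Bertini--Sard.} Invent. Math. {\bf 36} (1976), 295--312.

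\bibitem{wi}{\bf Witten E.}, {\em On quantum gauge theories in two dimensions.} Commun. Math. Phys. {\bf 141} (1991), 153--209.

\bibitem{woo}{\bf Woo A.}, {\em Ideals of the polynomial ring generated by irreducible symmetric group representations and Ellingsrud--Str{\o}mme cells on the Hilbert scheme.} Thesis, University of California, Berkeley, 2005.

\end{thebibliography}
\end{document}
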